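\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,paralist}
\usepackage{hyperref}

\newcommand{\dx}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Reach}{\mathcal{R}}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\title{Reachable States of Parabolic Neumann Problems}
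\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the states that the heat equation on the unit ball of $\R^N$ can attain under
square-integrable Neumann data. They form an explicit weighted Sobolev space of holomorphic
functions on the domain $|\Re z|+|\Im z|<1$ in $\C^N$. An exact description was previously known for $N=1$.
We also prove that balls are the only bounded Lipschitz domains on which every function
that is holomorphic near the closure of the corresponding complex domain can be reached.
\end{abstract}

\maketitle

\section{Introduction}

On a bounded Lipschitz domain $\Omega\subset\R^N$ consider the problem
\[
(P_{u_0,g})\quad\left\{\begin{aligned}
u_t(t,x)&=\Delta u(t,x), && 0<t<T,\ x\in\Omega,\\
\frac{\partial u(t,p)}{\partial\nu}&=g(t,p), && 0<t<T,\ p\in\partial\Omega,\\
u(0,x)&=u_0(x), && x\in\Omega,
\end{aligned}\right.
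\]
with square-integrable data. Nittka~\cite{Nit}, motivated in part by control theory, studied the
boundary regularity and the long-time behavior of its solutions for a given flux $g$.
We ask the converse question, which is the basic one if $g$ is regarded as a control:
which functions occur as $u(T)$? We write $\Reach_T(\Omega)$ for the set of these functions when $u_0=0$.

Each of them has a holomorphic extension to
\[
\E(\Omega)\coloneqq\{x+iy\in\C^N: x\in\Omega,\ |y|<\dist(x,\partial\Omega)\}.
\]
We prove two results about the converse. First, if $\Omega$ is the unit ball and $m>1+\frac N4$ is an integer,
then $\Reach_T(\Omega)$ consists exactly of the restrictions of those holomorphic functions $F$ on $\E(\Omega)$ for which
\begin{equation}\label{eq:intro}
\sum_{j=0}^m\int_{|x|+|y|<1}|\nabla^jF(x+iy)|^2\;
\frac{(1-|x|-|y|)^{2m-\frac{N+3}{2}}}{(|x|\,|y|)^{\frac{N-1}{2}}}\,\dx x\,\dx y<\infty
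\end{equation}
(Theorem~\ref{thm:ball}). Second, if $N\ge2$ and $\Omega$ is not a ball, then no boundary condition on $\E(\Omega)$
of this kind can describe the reachable states: some function that is holomorphic in a whole neighborhood of
$\overline{\E(\Omega)}$ cannot be reached in any time (Theorem~\ref{thm:rigid}).

The question goes back to Fattorini and Russell~\cite{FR}. For an interval, $\E(\Omega)$ is a square.
Martin, Rosier and Rouchon~\cite{MRR} related reachability to holomorphy, and Dard\'e and Ervedoza~\cite{DE}
showed that holomorphy near the closed square is sufficient. After further work in~\cite{HKT,KNT,Ors},
Hartmann and Orsoni~\cite{HO} identified the states reachable by $L^2$ Dirichlet data with the Bergman space of the square.
For Neumann data one obtains the functions with derivative in that space; see~\cite{KNT,HO,ELT}.
An isometry of this type for the half-line is due to Aikawa, Hayashi and Saitoh~\cite{AHS}.

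The closest earlier work in higher dimensions is that of Strohmaier and Waters~\cite{SW}.
They proved the extension to $\E(\Omega)$ for Lipschitz domains and showed that $\E(\Omega)$ cannot be enlarged.
For a ball they also proved that functions holomorphic near $\overline{\E(\Omega)}$ are reachable.
Ervedoza and Tendani-Soler~\cite{ET} obtained sufficient conditions on the ball for equations with lower order terms.
To our knowledge, the reachable space has not been identified as a space of holomorphic functions
for any bounded domain of dimension $N\ge2$, and it was not known whether the sufficient condition of~\cite{SW} is valid beyond balls.

\smallskip

The proof of~\eqref{eq:intro} starts from the following observation. If a solution $u$ is holomorphic in $z=x+iy$, then
\[
\partial_t|u|^2=\tfrac12(\Delta_x-\Delta_y)|u|^2 .
\]
The right hand side is the ultrahyperbolic operator, to which \'Asgeirsson's mean value theorem applies;
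see~\cite{Asg} and~\cite[\S7.3]{Hor}. For $N=1$ that theorem is d'Alembert's parallelogram rule, and it gives
\[
\frac{\dx}{\dx t}\int_{|x|+|y|<1}|u|^2=|u(t,1)|^2+|u(t,-1)|^2-|u(t,i)|^2-|u(t,-i)|^2 .
\]
So the Bergman norm gains energy at the real vertices and loses it at the imaginary ones.
We prove a weighted version of this balance in every dimension and use it twice.
\begin{enumerate}[(1)]
\item Discarding the loss bounds the final state by the control.
\item Under the rotation $z\mapsto iz$, which we borrow from~\cite{SW}, backward solutions on the real ball become forward
solutions on the imaginary ball. The loss is then governed by a well-posed problem, and the balance bounds a control by the final state.
\end{enumerate}
The negative result is a lower bound for the cost of reaching a plane wave.
It uses a direction in which a largest inscribed ball does not touch the boundary.

\smallskip

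Section~\ref{sec:sol} collects estimates for real solutions. Section~\ref{sec:hol} introduces the space~\eqref{eq:intro}
and proves the energy balance; the elementary estimate for the weight that appears in it is given in Appendix~\ref{app:weight}.
The ball is treated in Section~\ref{sec:reach} and all other domains in Section~\ref{sec:rigid}.

\section{Solutions}\label{sec:sol}

From now on $N\ge2$, the bounded Lipschitz domain $\Omega$ is connected, and functions are complex-valued.
We write $\|g\|$ for the norm of $L^2((0,T)\times\partial\Omega)$. Constants $C$ may depend on $\Omega$, $T$ and the integer $m$ fixed below,
and $a\approx b$ means $a/C\le b\le Ca$. For $z\in\C^N$ we put
\[
z^2\coloneqq\sum_jz_j^2,\qquad K(t,z)\coloneqq(4\pi t)^{-N/2}\e^{-z^2/4t}.
\]

A \emph{weak solution} of $(P_{u_0,g})$ is a function $u\in\mathrm C([0,T];L^2(\Omega))\cap L^2(0,T;H^1(\Omega))$ such that
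\begin{equation}\label{eq:weak}
\int_\Omega u(T)\psi(T)+\int_0^T\!\!\int_\Omega(\nabla u\cdot\nabla\psi-u\psi_t)
=\int_\Omega u_0\psi(0)+\int_0^T\!\!\int_{\partial\Omega}g\psi
\end{equation}
for all $\psi\in H^1(0,T;H^1(\Omega))$. By a cutoff in time it is enough to require this when $\psi(T)=0$.
According to~\cite[\S2]{Nit} there is exactly one weak solution, and
\begin{equation}\label{eq:energy}
\sup_{t}\|u(t)\|_{L^2(\Omega)}^2+\int_0^T\|u(t)\|_{H^1(\Omega)}^2\le C\|u_0\|_{L^2(\Omega)}^2+C\|g\|^2 .
\end{equation}

\begin{definition}
The \emph{reachable space} $\Reach_T(\Omega)$ is the set of all $F=u(T)$, where $u$ solves $(P_{0,g})$ for some
$g\in L^2((0,T)\times\partial\Omega)$. The \emph{cost} $\|F\|_{\Reach_T}$ is the least value of $\|g\|$ among these $g$.
We put $\|F\|_{\Reach_T}=\infty$ if $F$ is not reachable.
\end{definition}

By~\eqref{eq:energy}, $\Reach_T(\Omega)$ is a Hilbert space that is continuously embedded in $L^2(\Omega)$.
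Since a control can be switched on late, the cost does not increase with $T$.
The next two lemmas are known; we include the short proofs.

\begin{lemma}[cf.~\cite{SW}]\label{lem:layer}
The solution of $(P_{0,g})$ extends to a smooth function on $[0,T]\times\E(\Omega)$ that is holomorphic in $z$,
vanishes at $t=0$ and satisfies $u_t=\sum_j\partial_{z_j}^2u$. It is given by
\begin{equation}\label{eq:layer}
u(t,z)=\int_0^t\!\!\int_{\partial\Omega}\Bigl(g(t-\tau,p)K(\tau,z-p)+u(t-\tau,p)\,\nu(p)\cdot(\nabla K)(\tau,z-p)\Bigr)\dx p\,\dx\tau .
\end{equation}
\end{lemma}
\begin{proof}
For $x\in\Omega$ use~\eqref{eq:weak} on $[0,t]$ with $\psi(t',\cdot)=K(t+\eps-t',x-\cdot)$, integrate by parts in space and let $\eps\to0$.
This gives~\eqref{eq:layer} for $z=x$. If $z=x+iy\in\E(\Omega)$ and $p\in\partial\Omega$, then
$\Re(z-p)^2\ge\dist(x,\partial\Omega)^2-|y|^2>0$.
Hence the kernels, extended by zero to $\tau\le0$, are smooth in $(\tau,z)$ and holomorphic in $z$,
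with bounds that are uniform in $p$ and locally uniform in $z$.
\end{proof}

\begin{lemma}\label{lem:null}
For every $u_0\in L^2(\Omega)$ there is $g$ with $\|g\|\le C\|u_0\|_{L^2(\Omega)}$ such that the solution of $(P_{u_0,g})$ vanishes at time $T$.
\end{lemma}
\begin{proof}
Take $g=0$ up to time $T/2$. Then $\|u(T/2)\|_{H^1(\Omega)}\le C\|u_0\|_{L^2(\Omega)}$.
Extend $u(T/2)$ to a function in $H_0^1(B')$, where $B'\supset\overline\Omega$ is a ball.
By the theorem of Lebeau and Robbiano~\cite{LR}, the heat equation on $B'$ with zero Dirichlet data can be steered to zero in any time
by an $L^2$ source in any given nonempty open set, with norm bounded by a multiple of the $L^2$ norm of the initial value.
Choose this set outside $\overline\Omega$. The controlled solution is bounded in $L^2(T/2,T;H^2(B'))$,
and we take for $g$ its normal derivative on $\partial\Omega$.
\end{proof}

In the rest of this section and in the next two, $B$ is the unit ball, $S=\partial B$ and $\rho(x)=1-|x|^2$.
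We fix an integer $m>1+\frac N4$, so that $m\ge2$. We write $|\nabla^jf|^2$ for the sum of
$|\partial_{i_1}\cdots\partial_{i_j}f|^2$ over all indices, and
\[
[f]_k^2\coloneqq\sum_{j=0}^m\int_B|\nabla^jf|^2\rho^k .
\]
Hardy's inequality states that $\int_B|f|^2\rho^{k-2}\le C\int_B(|\nabla f|^2+|f|^2)\rho^k$ for $k>1$.
By iteration it yields
\begin{align}
\|f\|_{H^1(B)}^2+\int_B|\nabla^2f|^2\rho&\le C[f]_{2m-3}^2,\label{eq:hardy1}\\
\|f\|_{H^{1/2}(B)}^2+\sum_{j=1}^m\int_B|\nabla^jf|^2\rho^{2j-1}&\le C[f]_{2m-1}^2 .\label{eq:hardy2}
\end{align}
For the first term of~\eqref{eq:hardy2}, note that the squared norm of $\tau\mapsto f((1-\tau)\,\cdot)$ in
$L^2(0,\frac12;H^1(B))\cap H^1(0,\frac12;L^2(B))$ is at most $C\int_B(|f|^2+|\nabla f|^2)\rho$,
and that functions in this space have a trace in $H^{1/2}(B)$ at $\tau=0$; see~\cite[Ch.~1, \S3]{LM}.

\begin{lemma}\label{lem:real}
Every smooth solution $w$ of the heat equation on $[0,T]\times\overline B$ satisfies
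\begin{align}
\int_0^T[w(t)]_{2m-3}^2&\le C\int_0^T\!\!\int_S|\nabla w|^2+C\int_0^T\|w(t)\|_{H^1(B)}^2+C[w(0)]_{2m-1}^2,\label{eq:up}\\
\int_0^T\!\!\int_S|\nabla w|^2&\le C\int_0^T[w(t)]_{2m-3}^2+C[w(T)]_{2m-1}^2 .\label{eq:down}
\end{align}
\end{lemma}
\begin{proof}
Let $1\le j\le m-1$. Multiply $(\Delta-\partial_t)|\nabla^jw|^2=2|\nabla^{j+1}w|^2$ by $\rho^{2j-1}$ and integrate. This gives
\begin{equation}\label{eq:green}
\begin{aligned}
&2\int_0^T\!\!\int_B|\nabla^{j+1}w|^2\rho^{2j-1}+\int_B\bigl(|\nabla^jw(T)|^2-|\nabla^jw(0)|^2\bigr)\rho^{2j-1}\\
&\qquad=\int_0^T\!\!\int_B|\nabla^jw|^2\,\Delta(\rho^{2j-1})+2\delta_{j1}\int_0^T\!\!\int_S|\nabla w|^2 .
\end{aligned}
\end{equation}
We have $\Delta\rho=-2N$, and $\Delta(\rho^{2j-1})\le C\rho^{2j-3}$ for $j\ge2$.
By induction on $j$ and~\eqref{eq:hardy2}, the first term in~\eqref{eq:green} is therefore bounded by the right hand side of~\eqref{eq:up}.
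Since $\rho^{2m-3}\le\rho^{2j-1}$, this proves~\eqref{eq:up}.
Inequality~\eqref{eq:down} follows from~\eqref{eq:green} with $j=1$, together with~\eqref{eq:hardy1} and~\eqref{eq:hardy2}.
\end{proof}

We apply~\eqref{eq:up} to two kinds of solutions.

\begin{lemma}\label{lem:two}\mbox{}
\begin{enumerate}[(a)]
\item If $g$ is smooth on $[0,T]\times S$ and vanishes near $t=0$, then the solution $u$ of $(P_{0,g})$ on $B$
is smooth on $[0,T]\times\overline B$, and $\int_0^T[u(t)]_{2m-3}^2\le C\|g\|^2$.
\item If $\phi\in H^{1/2}(\R^N)$ is smooth near $\overline B$, then $v(t)\coloneqq K(t,\cdot)*\phi$ satisfies
\[
\int_0^T[v(t)]_{2m-3}^2\le C\|\phi\|_{H^{1/2}(\R^N)}^2+C[\phi]_{2m-1}^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Smoothness is classical~\cite[\S IV.5]{LSU}. Let $u_k$ and $g_k$ be the components of $u$ and $g$ in the spherical harmonics of degree $k\ge1$.
Dirichlet's principle and the energy identity for $u_k$ give
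\[
k\int_0^T\!\!\int_S|u_k|^2\le\int_0^T\!\!\int_B|\nabla u_k|^2\le\|g_k\|\Bigl(\int_0^T\!\!\int_S|u_k|^2\Bigr)^{1/2}.
\]
Hence
\[
\int_0^T\!\!\int_S|\nabla u|^2=\|g\|^2+\sum_{k\ge1}k(k+N-2)\int_0^T\!\!\int_S|u_k|^2\le N\|g\|^2 .
\]
Now use~\eqref{eq:up} and~\eqref{eq:energy}.

(b) The function $v$ is smooth on $[0,T]\times\overline B$. By Plancherel's theorem,
\[
\int_0^T\bigl(t^{-1/2}\|v(t)\|_{H^1(\R^N)}^2+t^{1/2}\|v(t)\|_{H^2(\R^N)}^2\bigr)\dx t\le C\|\phi\|_{H^{1/2}(\R^N)}^2 .
\]
The trace inequality $\int_S|\nabla v|^2\le C\|v\|_{H^1}\|v\|_{H^2}$ shows that the first two terms on the right of~\eqref{eq:up} obey the same bound.
\end{proof}

\section{Holomorphy}\label{sec:hol}

Let $\E\coloneqq\E(B)=\{x+iy:|x|+|y|<1\}$. This domain is convex and invariant under $z\mapsto iz$. We put
\[
\gamma\coloneqq2m-2-\tfrac N2>0,\qquad\ell(z)\coloneqq1-|x|-|y|,\qquad
W(z)\coloneqq\ell(z)^{\gamma+\frac12}\,(|x|\,|y|)^{\frac{1-N}2}.
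\]
Thus $W$ is the weight in~\eqref{eq:intro}. It is integrable on $\E$.

\begin{definition}
We denote by $X$ the space of holomorphic functions $F$ on $\E$ with
\[
\|F\|_X^2\coloneqq\sum_{j=0}^m\int_\E|\nabla^jF|^2\,W<\infty ,
\]
and we identify $F\in X$ with its restriction to $B$.
\end{definition}

The energy balance holds exactly for a different weight, namely
\begin{equation}\label{eq:kappa}
\kappa(x+iy)\coloneqq\int_0^1\Bigl(1-\frac{|x|^2}\sigma-\frac{|y|^2}{1-\sigma}\Bigr)_+^\gamma\,\bigl(\sigma(1-\sigma)\bigr)^{-N/2}\,\dx\sigma .
\end{equation}
By the Cauchy--Schwarz inequality, $\kappa$ vanishes outside $\E$. We define $\|F\|_\kappa$ like $\|F\|_X$, with $\kappa$ in place of $W$.

\begin{lemma}\label{lem:X}\mbox{}
\begin{enumerate}[(a)]
\item We have $\|F\|_\kappa\approx\|F\|_X$ for holomorphic functions $F$ on $\E$.
\item We have $[F]_{2m-1}\le C\|F\|_X$. In particular $X$ is continuously embedded in $L^2(B)$.
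\item The space $X$ is complete, and the polynomials are dense in it.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put
\[
W_0\coloneqq\ell^{\gamma+\frac12}\bigl((|x|+\ell)(|y|+\ell)\bigr)^{\frac{1-N}2},\qquad
J\coloneqq\Bigl(1+\frac\ell{|x|}\Bigr)\Bigl(1+\frac\ell{|y|}\Bigr).
\]
Then $W=W_0J^{(N-1)/2}$, and Lemma~\ref{lem:kappa} gives $W_0/C\le\kappa\le CW_0J^{N-1}$.
So it suffices to show that $\int_\E|G|^2W_0J^{N-1}\le C\int_\E|G|^2W_0$ for every holomorphic $G$.
On the ball in $\C^N$ with center $z$ and radius $\ell(z)/5$, the functions $\ell$ and $W_0$ vary by bounded factors.
The mean of $J^{N-1}$ over this ball is bounded, because $|x|^{1-N}$ is locally integrable in $\R^N$.
The claim now follows from Fubini's theorem and the mean value inequality
\begin{equation}\label{eq:mean}
|G(z)|^2\le C\ell(z)^{-2N}\int_{|\zeta-z|<\ell(z)/10}|G(\zeta)|^2 .
\end{equation}

(b) At real points we have $\ell\approx\rho$ and $W_0=\ell^{2m-1-N}$.
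Multiply~\eqref{eq:mean} by $\ell^{2m-1}$ and integrate over $z\in B$.
By Fubini's theorem, $\int_B|G|^2\rho^{2m-1}\le C\int_\E|G|^2W_0$. Apply this to the derivatives of $F$.
The embedding into $L^2(B)$ follows from~\eqref{eq:hardy2}.

(c) Completeness follows from~\eqref{eq:mean}. For $0<r<1$ we have $W(z/r)\le W(z)$ on $r\E$.
Hence, for $F\in X$, the integrals defining $\|F(r\,\cdot)\|_X^2$ are uniformly small near $\partial\E$ when $r$ is close to $1$,
and so $F(r\,\cdot)\to F$ in $X$ as $r\to1$.
Each $F(r\,\cdot)$ is holomorphic near the compact convex set $\overline\E$.
By the Oka--Weil theorem it is a limit of polynomials, uniformly on a smaller neighborhood of $\overline\E$ and hence in $X$.
\end{proof}

The following identity is the main tool. Formula~\eqref{eq:asg} in its proof is a weighted form of \'Asgeirsson's theorem.

\begin{proposition}\label{prop:balance}
Let $U$ be a neighborhood of $\overline\E$. Let $w$ be smooth on $[0,T]\times U$ and holomorphic in $z$, with $w_t=\sum_j\partial_{z_j}^2w$. Then
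\begin{equation}\label{eq:balance}
\|w(T)\|_\kappa^2-\|w(0)\|_\kappa^2=c_0\int_0^T\bigl([w(t,\cdot)]_{2m-3}^2-[w(t,i\,\cdot)]_{2m-3}^2\bigr)\dx t ,
\end{equation}
where $c_0\coloneqq2\gamma\int_B\rho^{\gamma-1}$.
\end{proposition}
\begin{proof}
Let $\Phi(x,y)$ be smooth near $\overline\E$. For $0\le\sigma\le1$ put
\[
\Theta(\sigma)\coloneqq\int_{|\xi|^2+|\eta|^2<1}\Phi\bigl(\sqrt\sigma\,\xi,\sqrt{1-\sigma}\,\eta\bigr)\,q^{\gamma-1}\,\dx\xi\,\dx\eta,
\qquad q\coloneqq1-|\xi|^2-|\eta|^2 .
\]
The arguments of $\Phi$ lie in $\overline\E$.
We have $2\gamma\,\xi\,q^{\gamma-1}=-\nabla_\xi q^\gamma$, and likewise for $\eta$.
So integration by parts gives, for $0<\sigma<1$,
\begin{align*}
\Theta'(\sigma)&=\int\Bigl(\frac{\xi\cdot\nabla_x\Phi}{2\sqrt\sigma}-\frac{\eta\cdot\nabla_y\Phi}{2\sqrt{1-\sigma}}\Bigr)q^{\gamma-1}\,\dx\xi\,\dx\eta\\
&=\frac1{4\gamma}\int(\Delta_x\Phi-\Delta_y\Phi)\bigl(\sqrt\sigma\,\xi,\sqrt{1-\sigma}\,\eta\bigr)\,q^\gamma\,\dx\xi\,\dx\eta .
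\end{align*}
Integrating out $\eta$ and using $\gamma-1+\frac N2=2m-3$, we find
\[
\Theta(1)=\frac{c_0}{2\gamma}\int_B\Phi(\xi,0)\rho(\xi)^{2m-3}\,\dx\xi ,
\]
and $\Theta(0)$ is the same expression with $\Phi(0,\xi)$.
We integrate $\Theta'$ over $(0,1)$ and substitute $x=\sqrt\sigma\,\xi$, $y=\sqrt{1-\sigma}\,\eta$. The result is
\begin{equation}\label{eq:asg}
\int_\E(\Delta_x\Phi-\Delta_y\Phi)\,\kappa=2c_0\int_B\bigl(\Phi(\xi,0)-\Phi(0,\xi)\bigr)\rho(\xi)^{2m-3}\,\dx\xi .
\end{equation}
By the Cauchy--Riemann equations,
\[
\Delta_x|w|^2=2|\nabla w|^2+2\Re(\overline ww_t),\qquad\Delta_y|w|^2=2|\nabla w|^2-2\Re(\overline ww_t).
\]
Thus $(\Delta_x-\Delta_y)|w|^2=2\partial_t|w|^2$, and the same holds for every derivative of $w$.
Apply~\eqref{eq:asg} to $\Phi=\sum_{j\le m}|\nabla^jw(t)|^2$ and integrate in $t$.
\end{proof}

\section{Reachability}\label{sec:reach}

We can now prove the first main result.

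\begin{theorem}\label{thm:ball}
Let $B$ be the unit ball of $\R^N$, let $T>0$, and let $m>1+\frac N4$ be an integer.
Then $\Reach_T(B)=X$, with equivalent norms.
\end{theorem}
\begin{proof}
\emph{Reachable states lie in $X$.}
Let $g$ be as in Lemma~\ref{lem:two}(a) and let $u$ solve $(P_{0,g})$.
By Lemma~\ref{lem:layer}, for $0<r<1$ the function $w(t,z)\coloneqq u(r^2t,rz)$ satisfies the hypotheses of Proposition~\ref{prop:balance},
and $w(0)=0$. Dropping the negative term in~\eqref{eq:balance}, we get
\[
\|u(r^2T,r\,\cdot)\|_\kappa^2\le c_0\int_0^T[u(r^2t,r\,\cdot)]_{2m-3}^2\,\dx t .
\]
Let $r\to1$. The right hand side converges, because $u$ is smooth on $[0,T]\times\overline B$.
Fatou's lemma and Lemmas~\ref{lem:two}(a) and~\ref{lem:X}(a) give
\[
\|u(T)\|_X\le C\|g\| .
\]
Such $g$ are dense in $L^2((0,T)\times S)$, and $X$ is complete and embedded in $L^2(B)$.
In view of~\eqref{eq:energy}, the estimate therefore holds for all $g$.

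\smallskip
\emph{Elements of $X$ are reachable.}
The space $\Reach_T(B)$ is complete and embedded in $L^2(B)$.
By Lemma~\ref{lem:X} it is thus enough to prove $\|F\|_{\Reach_T}\le C\|F\|_X$ for polynomials $F$.

Put $P(z)\coloneqq F(-iz)$. Then $\|P\|_X=\|F\|_X$, so Lemma~\ref{lem:X}(b) and~\eqref{eq:hardy2} give
\[
\|P\|_{H^{1/2}(B)}+[P]_{2m-1}\le C\|F\|_X .
\]
Apply a fixed extension operator from $H^{1/2}(B)$ to $H^{1/2}(\R^N)$ to the function $P((1+\eps)\,\cdot)$ and scale back.
For small $\eps>0$, depending on $P$, this produces a function $\phi$ with
\[
\phi=P\ \text{ on }(1+\eps)B,\qquad\|\phi\|_{H^{1/2}(\R^N)}\le C\|F\|_X ,
\]
where $C$ does not depend on $P$ or $\eps$. For $t>0$ and $z\in\C^N$ let
\begin{align*}
v(t,z)&\coloneqq\int_{\R^N}K(t,z-\xi)\phi(\xi)\,\dx\xi\\
&=(\e^{t\Delta}P)(z)+\int_{|\xi|\ge1+\eps}K(t,z-\xi)(\phi-P)(\xi)\,\dx\xi .
\end{align*}
The first summand is a polynomial in $(t,z)$. For $z\in\overline\E$ and $|\xi|\ge1$ we have
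\[
\Re(z-\xi)^2\ge(|\xi|-|x|)^2-(1-|x|)^2\ge(|\xi|-1)^2 .
\]
Hence the second summand and all its derivatives tend to zero as $t\to0$, uniformly on a neighborhood of $\overline\E$.
So $v$ extends smoothly to $t=0$ on that neighborhood, with $v(0)=P$.

Now define
\[
u(t,z)\coloneqq v(T-t,iz).
\]
This function satisfies the hypotheses of Proposition~\ref{prop:balance}. Moreover $u(T)=F$ and $u(t,ix)=v(T-t,-x)$.
By~\eqref{eq:balance} and Lemma~\ref{lem:two}(b),
\[
\int_0^T[u(t)]_{2m-3}^2\le\frac1{c_0}\|F\|_\kappa^2+\int_0^T[v(t)]_{2m-3}^2\le C\|F\|_X^2 .
\]
It follows from~\eqref{eq:down} and Lemma~\ref{lem:X}(b) that $g_1\coloneqq\partial u/\partial\nu$ satisfies $\|g_1\|\le C\|F\|_X$.

Thus $g_1$ steers $u(0)$ to $F$. The formula for $v(T,ix)$ gives
\[
\|u(0)\|_{L^2(B)}\le C\|\phi\|_{L^2(\R^N)}\le C\|F\|_X .
\]
By Lemma~\ref{lem:null} there is $g_2$ with $\|g_2\|\le C\|F\|_X$ that steers $u(0)$ to $0$.
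Then $g_1-g_2$ steers $0$ to $F$.
\end{proof}

In particular $X$ does not depend on $m$. Some further consequences can be read off from the norm.

\begin{corollary}\label{cor:ball}\mbox{}
\begin{enumerate}[(a)]
\item Let $k>\frac{N+1}4$ be an integer. Every holomorphic function on $\E$ whose derivatives up to order $k$ are bounded is reachable.
On the disc, Lipschitz continuity on $\E$ is therefore sufficient.
\item A function $F$ on $\E$ is reachable if and only if $F(i\,\cdot)$ is.
\item The product of a reachable state with a holomorphic function on $\E$ whose derivatives up to order $m$ are bounded is reachable.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a) choose $m\ge k$. Cauchy's estimates give $|\nabla^jF|\le C\ell^{k-m}$ for $j\le m$.
The function $\ell^{2k-(N+3)/2}(|x|\,|y|)^{(1-N)/2}$ is integrable on $\E$, since $2k-\frac{N+3}2>-1$.
Parts (b) and (c) are immediate from the definition of $X$.
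\end{proof}

\begin{remark}
By Lemma~\ref{lem:null}, the set of states reachable from any $u_0\in L^2(\Omega)$ is again $\Reach_T(\Omega)$.
It is also unchanged under the Robin condition $\partial u/\partial\nu+\beta u=g$ with $\beta\in L^\infty(\partial\Omega)$,
because $\beta u$ is square-integrable on the lateral boundary and can be absorbed into $g$.
Both main theorems therefore hold for these problems too.
\end{remark}

\section{Rigidity}\label{sec:rigid}

Let $R$ be the radius of a largest ball contained in $\Omega$. Then $|\Im z|\le R$ on $\overline{\E(\Omega)}$.
For a unit vector $e$, the plane wave $\e^{-i\lambda e\cdot z}$ therefore has supremum $\e^{R\lambda}$ on $\E(\Omega)$.
If $\Omega$ is a ball, then by Theorem~\ref{thm:ball} its cost is at most this number times a power of $\lambda$.
On every other domain there is a direction in which the cost is exponentially larger.

\begin{proposition}\label{prop:wave}
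Suppose that $\Omega$ is not a ball. Then there are a unit vector $e$ and a number $\delta>0$ such that, for every $T>0$
and all sufficiently large $\lambda$,
\[
\|\e^{-i\lambda e\cdot x}\|_{\Reach_T}\ge\e^{(R+\delta)\lambda}.
\]
\end{proposition}
\begin{proof}
After a translation and a dilation, $R=1$ and the unit ball $B$ lies in $\Omega$.
Since $\Omega$ is connected and different from $B$, it contains a point of $\partial B$.
After a rotation this point is $e\coloneqq e_N$. Hence
\begin{equation}\label{eq:geom}
|p|\ge1\quad\text{and}\quad p\ne e_N\qquad\text{for all }p\in\partial\Omega .
\end{equation}
We write $z=(z',z_N)$ and $p=(p',p_N)$.
The idea is that averaging in $z'$ removes the influence of all boundary points except those near $-e_N$.
What remains is too small to the side of the point $ie_N$ to produce the plane wave.

\smallskip
\emph{Step 1: the setting.} Let
\[
D_0\coloneqq\{\omega\in\C:|\omega+4i|\le1\},\qquad
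D_1\coloneqq\{\omega\in\C:|\omega|<6,\ \Re\omega-\Im\omega>1\}.
\]
The convex domain $D_1$ contains $D_0$ and the point $\omega_1\coloneqq3+i$.
By the two constants theorem there is $\theta\in(0,1)$ such that
\begin{equation}\label{eq:twoconst}
|H(\omega_1)|\le\sup_{D_0}|H|^\theta\,\sup_{D_1}|H|^{1-\theta}
\end{equation}
for every bounded holomorphic function $H$ on $D_1$. For $0<\eps\le\frac1{36}$ and $p\in\partial\Omega$ put
\begin{align*}
Q(p,\omega)&\coloneqq|p'|^2+\Re(i+\eps\omega-p_N)^2\\
&=|p|^2-1-2\eps(\Im\omega+p_N\Re\omega)+\eps^2\Re(\omega^2).
\end{align*}
There is a constant $C_1$, depending only on $\Omega$, such that for $\omega\in D_1$
\begin{equation}\label{eq:Q1}
Q(p,\omega)\ge|p|^2-1-C_1\eps\ge-C_1\eps .
\end{equation}
If $|p+e_N|\le\frac1{12}$ and $\omega\in D_1$, then $-(\Im\omega+p_N\Re\omega)\ge\frac12$, and so
\begin{equation}\label{eq:Q2}
Q(p,\omega)\ge\eps-36\eps^2\ge0 .
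\end{equation}
If $\omega\in D_0$ and $y'\in\R^{N-1}$ satisfies $|y'|^2\le\eps$, then the point $z=(iy',i+\eps\omega)$ has
$|\Re z|\le\eps$ and $|\Im z|^2\le\eps+(1-3\eps)^2$. Therefore $z\in\E(\Omega)$, and
\begin{equation}\label{eq:Q3}
\Re(z-p)^2\ge(1-\eps)^2-\eps-(1-3\eps)^2\ge2\eps\qquad\text{for all }p\in\partial\Omega .
\end{equation}
Taking $y'=0$ shows that $Q\ge0$ for $\omega\in D_0$.

By~\eqref{eq:geom} and compactness there is $\eta>0$ such that every $p\in\partial\Omega$ with $|p+e_N|\ge\frac1{12}$ satisfies
\begin{equation}\label{eq:alt}
|p|^2-1\ge\eta\qquad\text{or}\qquad|p'|\ge\eta .
\end{equation}
We fix $L\coloneqq\max\{4C_1,\,1+7/\theta\}$. Then we fix $\eps\le\frac1{36}$ so small that
\begin{equation}\label{eq:eps}
C_1\eps\le\frac\eta2,\qquad L\eps\le\min\Bigl\{\frac\eta{2L},\,\frac{\eta^2}{2L^3}\Bigr\},
\end{equation}
and we put $\delta\coloneqq\eps/4$. None of these numbers depends on $T$.
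Below, $\lambda$ is large and $C$ is independent of $\lambda$.

\smallskip
\emph{Step 2: averaging.}
Suppose that $\e^{-i\lambda x_N}$ is reached by a control with $\|g\|\le\e^{(1+\delta)\lambda}$.
Write $s\coloneqq1/(4\tau)$. By~\eqref{eq:layer}, \eqref{eq:energy} and the identity theorem,
\begin{equation}\label{eq:rep}
\e^{-i\lambda z_N}=\int_0^T\!\!\int_{\partial\Omega}s^{\frac N2+1}\bigl(a(\tau,p)+b(\tau,p)\cdot z\bigr)\,\e^{-s(z-p)^2}\,\dx p\,\dx\tau
\end{equation}
on $\E(\Omega)$, where $\|a\|_{L^1}+\|b\|_{L^1}\le C\e^{(1+\delta)\lambda}$. Define
\[
(\mathcal Af)(\omega)\coloneqq\frac1Z\int_{|y'|^2\le\eps}\e^{-2L\lambda|y'|^2}f(iy',i+\eps\omega)\,\dx y',
\]
where $Z$ is chosen so that $\mathcal A1=1$. Then $1/Z\le\lambda^C$.
Applied to the left hand side of~\eqref{eq:rep}, $\mathcal A$ gives $\e^\lambda\e^{-i\eps\lambda\omega}$ for $\omega\in D_0$.
On the right hand side we use that, for $z=(iy',i+\eps\omega)$,
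\begin{equation}\label{eq:factor}
\e^{-2L\lambda|y'|^2}\e^{-s(z-p)^2}=\e^{-\mu|y'|^2+2isy'\cdot p'}\;\e^{-s(|p'|^2+(i+\eps\omega-p_N)^2)},
\end{equation}
with $\mu\coloneqq2L\lambda-s$. The last factor has modulus $\e^{-sQ(p,\omega)}$.

We split the pairs $(s,p)$ into four classes. In each class we estimate $\mathcal A$ applied to
$s^{N/2+1}f(z)\e^{-s(z-p)^2}$, where $f$ is $1$ or a coordinate $z_j$.
In the first three classes $s\le L\lambda$, so that $L\lambda\le\mu\le2L\lambda$.
\begin{enumerate}[(i)]
\item Let $s\le\lambda/L$. By~\eqref{eq:Q1} the bound is $\lambda^C\e^{C_1\eps\lambda/L}\le\lambda^C\e^{\eps\lambda/4}$ on $D_1$.
\item Let $\lambda/L<s\le L\lambda$ and $|p+e_N|\le\frac1{12}$. By~\eqref{eq:Q2} the bound is $\lambda^C$ on $D_1$.
\item Let $\lambda/L<s\le L\lambda$ and $|p+e_N|>\frac1{12}$. We claim the bound $\lambda^C\e^{-L\eps\lambda}$ on $D_0$.
In the first case of~\eqref{eq:alt} we have $Q\ge\eta/2$, and the claim follows from~\eqref{eq:eps}.
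In the second case we use $Q\ge0$ and integrate the first factor on the right of~\eqref{eq:factor}, multiplied by $1$ or by $y_j'$.
The integral over all of $\R^{N-1}$ has modulus at most
\[
C\e^{-s^2|p'|^2/\mu}\le C\e^{-\eta^2\lambda/(2L^3)}\le C\e^{-L\eps\lambda}.
\]
The integral over $|y'|^2>\eps$ has modulus at most $C\e^{-\mu\eps}\le C\e^{-L\eps\lambda}$.
\item Let $s>L\lambda$. By~\eqref{eq:Q3} the bound is $Cs^{N/2+1}\e^{-2\eps s}\le C\e^{-L\eps\lambda}$ on $D_0$.
\end{enumerate}

\smallskip
\emph{Step 3: conclusion.}
Let $\e^\lambda G(\omega)$ be the total contribution of classes (i) and (ii).
Since $s$ is bounded in these classes, $G$ is entire. For large $\lambda$ we have
\[
|G|\le\lambda^C\e^{\eps\lambda/2}\le\e^{3\eps\lambda/4}\qquad\text{on }D_1 .
\]
Hence $H(\omega)\coloneqq\e^{-i\eps\lambda\omega}-G(\omega)$ satisfies $|H|\le\e^{7\eps\lambda}$ on $D_1$.
On $D_0$, the function $\e^\lambda H$ is the contribution of classes (iii) and (iv), so $|H|\le\e^{(1-L)\eps\lambda}$ there.
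By~\eqref{eq:twoconst} and the choice of $L$ we obtain $|H(\omega_1)|\le1$. But $\Im\omega_1=1$, and therefore
\[
|H(\omega_1)|\ge\e^{\eps\lambda}-\e^{3\eps\lambda/4}.
\]
This is a contradiction for large $\lambda$.
\end{proof}

The second main result follows.

\begin{theorem}\label{thm:rigid}
Let $\Omega\subset\R^N$, $N\ge2$, be a bounded connected Lipschitz domain. The following assertions are equivalent:
\begin{enumerate}[(i)]
\item $\Omega$ is a ball;
\item every function that is holomorphic in a neighborhood of $\overline{\E(\Omega)}$ belongs to $\Reach_T(\Omega)$ for all $T>0$;
\item every such function belongs to $\Reach_T(\Omega)$ for some $T>0$.
\end{enumerate}
If $\Omega$ is not a ball, there is a counterexample to (iii) of the form $h(e\cdot z)$,
where $e$ is a unit vector and $h$ is bounded and holomorphic on a strip $|\Im\zeta|<R'$ with $R'>R$.
\end{theorem}
\begin{proof}
That (i) implies (ii) is the theorem of~\cite{SW}, and it is also contained in Theorem~\ref{thm:ball}.
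Clearly (ii) implies (iii).

Suppose that $\Omega$ is not a ball. Take $e$ and $\delta$ from Proposition~\ref{prop:wave} and put $R'\coloneqq R+\delta/2$.
Let $\mathcal H$ be the Banach space of bounded holomorphic functions on the strip $|\Im\zeta|<R'$.
For $h\in\mathcal H$ the function $h(e\cdot z)$ is holomorphic near $\overline{\E(\Omega)}$. For $k\in\mathbb N$ let
\[
\mathcal H_k\coloneqq\{h\in\mathcal H:\|h(e\cdot x)\|_{\Reach_k}\le k\}.
\]
This set is convex and symmetric. It is closed, since bounded sets of controls are weakly precompact.
If it had an interior point, we would have $\|h(e\cdot x)\|_{\Reach_k}\le C\|h\|_{\mathcal H}$ for all $h\in\mathcal H$.
For $h(\zeta)=\e^{-i\lambda\zeta}$, whose norm is $\e^{R'\lambda}$, this contradicts Proposition~\ref{prop:wave}.
By Baire's theorem some $h\in\mathcal H$ lies in no $\mathcal H_k$.
Since the cost does not increase with $T$, the function $h(e\cdot x)$ is not reachable in any time.
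\end{proof}

\begin{remark}
Convexity and analyticity of the boundary do not help: the theorem applies to every ellipsoid other than a ball.
In dimension one the obstruction is absent, because~\eqref{eq:geom} cannot be arranged on an interval.
We do not obtain a description of $\Reach_T(\Omega)$ when $\Omega$ is not a ball.
Theorem~\ref{thm:rigid} shows that any such description must involve more than holomorphy on $\E(\Omega)$ and regularity at its boundary.
\end{remark}

\appendix
\section{The size of the weight}\label{app:weight}

We prove the estimate used in Lemma~\ref{lem:X}, with $W_0$ and $J$ as defined there.

\begin{lemma}\label{lem:kappa}
At all points of $\E$ with $x\ne0$ and $y\ne0$ we have $W_0/C\le\kappa\le CW_0J^{N-1}$.
\end{lemma}
\begin{proof}
Put $a\coloneqq|x|$ and $b\coloneqq|y|$, so that $a+b+\ell=1$. Let
\[
q(\sigma)\coloneqq1-\frac{a^2}\sigma-\frac{b^2}{1-\sigma}.
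\]
The maximum of $q$ on $(0,1)$ is $1-(a+b)^2$, which lies in $(0,2\ell]$. Hence
\[
\sigma(1-\sigma)q(\sigma)=(\sigma-\sigma_-)(\sigma_+-\sigma)
\]
with $0<\sigma_-<\sigma_+<1$. Comparing coefficients, we find
\begin{gather*}
\sigma_-\sigma_+=a^2,\qquad\sigma_-+\sigma_+=2a+\ell(\ell+2b)\in[a+\ell,\,2(a+\ell)],\\
(\sigma_+-\sigma_-)^2=\ell(\ell+2a)(\ell+2b)(2-\ell)\approx\ell(a+\ell)(b+\ell).
\end{gather*}
Together with the symmetry $(a,b,\sigma)\mapsto(b,a,1-\sigma)$, this gives
\[
\sigma_+\approx a+\ell,\qquad\sigma_-\approx\frac{a^2}{a+\ell},\qquad
1-\sigma_-\approx b+\ell,\qquad1-\sigma_+\approx\frac{b^2}{b+\ell}.
\]

On the middle third of $(\sigma_-,\sigma_+)$ we have $\sigma\approx a+\ell$ and $1-\sigma\approx b+\ell$, hence $q\approx\ell$.
The contribution of this interval to~\eqref{eq:kappa} is therefore comparable to
\[
\ell^\gamma\,(\sigma_+-\sigma_-)\,\bigl((a+\ell)(b+\ell)\bigr)^{-N/2}\approx W_0 .
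\]
This is the lower bound.

For the upper bound we use $q\le2\ell$ and $\sigma(1-\sigma)\ge\sigma_-(1-\sigma_+)$ on $(\sigma_-,\sigma_+)$. They give
\[
\kappa\le C\ell^\gamma\Bigl(\frac{a^2b^2}{(a+\ell)(b+\ell)}\Bigr)^{\frac{1-N}2}
\int_{\sigma_-}^{\sigma_+}\frac{\dx\sigma}{\sqrt{\sigma(1-\sigma)}} .
\]
The integrand is at most $\sigma^{-1/2}+(1-\sigma)^{-1/2}$. So the integral is at most
\[
2(\sigma_+-\sigma_-)\bigl(\sigma_+^{-1/2}+(1-\sigma_-)^{-1/2}\bigr)\le C\ell^{1/2},
\]
and we arrive at $\kappa\le CW_0J^{N-1}$.
\end{proof}

\end{document}
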